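\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\newtheorem{headcor}[headthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\length}{length}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
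\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[Birational Boundedness of $\varepsilon$-lc Fano Varieties]{Birational Boundedness of $\varepsilon$-lc Fano Varieties in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 14J45, 14G17; Secondary 14E05, 13A18, 13A35.}
\keywords{Fano varieties, BAB conjecture, positive characteristic, imperfect fields, log canonical thresholds, Cartier operator.}

\begin{abstract}
We prove the weak Borisov--Alexeev--Borisov conjecture in every dimension and every positive characteristic: $\varepsilon$-lc Fano varieties have bounded anticanonical volume and are birationally bounded. We also prove Ambro's conjecture that their $\alpha$-invariants are bounded away from zero. The results hold over algebraically closed fields and over function fields. They use neither resolution of singularities nor the minimal model program.
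\end{abstract}
\maketitle

\section{Introduction}

According to the Borisov--Alexeev--Borisov (BAB) conjecture, $\varepsilon$-lc Fano varieties of a given dimension are bounded. Alexeev settled the case of surfaces over algebraically closed fields \cite{Alexeev}. In characteristic zero, Birkar proved the conjecture together with three of its main ingredients: effective birationality, the upper bound for the volume, known as weak BAB, and the lower bound for log canonical thresholds conjectured by Ambro \cite{BirkarI,BirkarII}. His arguments rest on resolution, vanishing theorems and the MMP.

In positive characteristic one must also allow imperfect fields, because generic fibres of Mori fibre spaces are defined over them. Geometrically integral $\varepsilon$-klt del Pezzo surfaces were treated by Bernasconi--Martin \cite{BM} and, in characteristics $2$, $3$ and $5$, by Bhutani--Das \cite{BD}. Bhutani--Tanaka--Waldron proved boundedness for surfaces over fields of bounded $p$-degree \cite{BTW}, and Tanaka showed that some condition on the field is necessary \cite{Tanaka}. For threefolds over algebraically closed fields, partial results of Das and Sato \cite{Das,Sato} were followed by the work of Liu and Jiang, which gives boundedness in large characteristic \cite{Liu,Jiang}. We prove Birkar's three statements in all dimensions and for all primes.

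\begin{headthm}\label{thm:main}
Fix a prime $p$, a positive integer $d$ and a real number $0<\varepsilon\le1$. There are positive constants $m_0$, $V$ and $t$ with the following property. Let $k$ be a finitely generated extension of an algebraically closed field $k_0$ of characteristic $p$. Let $X$ be a normal projective variety over $k$ with $H^0(X,\cO_X)=k$ and $\dim X+\trdeg(k/k_0)\le d$. Let $\Delta\ge0$ be a $\Q$-divisor such that $(X,\Delta)$ is $\varepsilon$-lc and $-(K_X+\Delta)$ is nef and big. Then:
\begin{enumerate}
\item $|-mK_X|$ defines a birational map for every $m\ge m_0$;
\item $\vol(-K_X)\le V$;
\item $(X,\Delta+tD)$ is log canonical for every effective $D\sim_\Q-(K_X+\Delta)$.
\end{enumerate}
One can take $m_0=C\varepsilon^{-3}$, with $C$ depending only on $p$ and $d$.
\end{headthm}

The variety $X$ need not be geometrically reduced, $\Q$-factorial or $F$-split. We do not bound the Cartier index of $K_X$, so Theorem~\ref{thm:main} stops short of boundedness up to isomorphism.

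\medskip
\paragraph{\textbf{Strategy of the proof.}}
The anticanonical ring is stable under the Cartier operator, and the log discrepancy of a valuation is the norm of this operator. We therefore study filtered algebras stable under a $p^{-1}$-linear map. This class is closed under degeneration along Abhyankar valuations, and finite generation plays no role.

There are four steps. First, a filtration compatible with the Cartier operator is dominated by valuations of controlled log discrepancy (Proposition~\ref{prop:shilov}). This replaces vanishing theorems. Second, every such algebra admits a fibration whose generic fibre is bounded and whose base is very positive (Proposition~\ref{prop:fibration}). Third, when one minimises the log discrepancy subject to conditions of degree $m$, it suffices to use valuations that have coordinates of degree $O(m)$ (Theorem~\ref{thm:linear}). This replaces resolution. Finally, this linear bound drives an iteration which converges faster than any power of the degree. Dirichlet approximation costs only a fixed power, and comparing the two rates gives a uniform Izumi inequality (Theorem~\ref{thm:izumi}). This replaces boundedness of complements.

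Several ideas come from earlier work. Log discrepancies defined by $p^{-e}$-linear maps were studied by Canton \cite{Canton}. Lemmas~\ref{lem:adjoint} and~\ref{lem:expand} adapt standard arguments on test ideals and Frobenius jets; see \cite{Blickle,MS}. The fibration is constructed by the differentiation and gap method of \cite{EKL,Nakamaye,HK,AI}. Lemma~\ref{lem:cones} is a quantitative form of the polyhedral structure found by Bieri--Groves \cite{BG}. Theorem~\ref{thm:izumi} is modelled on \cite[Theorem~1.8]{BirkarII}, and is related to the Jonsson--Musta\c t\u a conjecture \cite{JM,Xu}.

\begin{headcor}[Corollary~\ref{cor:bir}]
Over an algebraically closed field of positive characteristic, $\varepsilon$-lc weak Fano varieties of fixed dimension are birationally bounded. The generic fibres of $\varepsilon$-lc Mori fibre spaces of fixed dimension are birational to subvarieties of bounded degree in a fixed projective space.
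\end{headcor}

\section{Preliminaries}

\subsection{Notation and conventions}
Throughout, $k_0$ is algebraically closed of characteristic $p$, and $k_0\subset k\subset K$ are finitely generated extensions. We put $d:=\trdeg(K/k_0)$ and $n:=\trdeg(K/k)$. The letter $q=p^e$ denotes a power of $p$. The letter $C$ denotes a constant $\ge1$ which depends only on $p$ and $d$ and may change from line to line.

Valuations are trivial on $k$. They are real valued unless called \emph{Krull} valuations. A \emph{semivaluation} on a ring may take the value $\infty$ on a nonzero prime ideal.

An additive map $\varphi:K\to K$ is \emph{$q^{-1}$-linear} if $\varphi(f^qg)=f\varphi(g)$. For $\varphi\ne0$ and a valuation $v$, put
$$
a(v,\varphi):=\sup_{\varphi(f)\ne0}\frac{v(f)-q\,v(\varphi f)}{q-1}=\sup_{\varphi(f)=1}\frac{v(f)}{q-1}\in\R\cup\{\infty\}.
$$
A \emph{trace} is a nonzero $p^{-1}$-linear map $\theta$. Every other trace has the form $\theta(y\,\cdot)$. We call $a(v):=a(v,\theta)$ the \emph{log discrepancy} of $v$. If $\theta(f)=1$, then $\theta^e(f^{(q-1)/(p-1)})=1$. It follows that
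\begin{equation}\label{eq:twist}
a\bigl(v,\theta^e(y\,\cdot)\bigr)=a(v)-\frac{v(y)}{q-1}.
\end{equation}
The basic example is $\theta_\omega(f)=\mathcal C(f\omega)/\omega$, where $0\neq\omega\in\Omega^d_{K/k_0}$ and $\mathcal C$ is the Cartier operator. For a prime divisor $E$ on a normal model, $a(\ord_E,\theta_\omega)=\ord_E(\omega)+1$.

\subsection{Trace algebras}

\begin{definition}
A \emph{trace algebra} over $k$ of \emph{defect} $\le\kappa$ consists of a trace $\theta$, a $k$-subalgebra $A$ with fraction field $K$, and a function $\deg:A\setminus0\to[0,\infty)$. We require that $\deg$ vanishes on $k^\times$, that $\deg fg\le\deg f+\deg g$, that $A_m:=\{\deg\le m\}\cup\{0\}$ is a $k$-subspace of finite dimension $O(m^n)$, and that
$$\theta(A_{pm})\subset A_{m+\kappa}\qquad\text{for all real }m\ge0.$$
The \emph{level} of $A$ is the least $m$ such that $A_m$ spans $K$ over $K^p$. We call $A$ \emph{normalised} if its level and defect are at most $1$.
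\end{definition}

Iteration gives $\theta^e(A_{qm})\subset A_{m+2\kappa}$. \emph{Rescaling by $M$} means replacing $A_m$ by $A_{Mm}$, which divides level and defect by $M$. If the level is at most $m$, then $A_m$ contains a $p$-basis of $K$, and hence a transcendence basis of $K/k$. For valuations $v,w$ we write
$$
|v-w|_m:=\frac1m\sup_{0\ne f\in A_m}|v(f)-w(f)|,\qquad \dist(v,w):=\sup_{m>0}|v-w|_m,\qquad\|v\|:=\dist(v,0).
$$

\begin{lemma}\label{lem:adjoint}
Let $\varphi\ne0$ be $q^{-1}$-linear with $\varphi(A_{ql})\subset A_{l+1}$ for all $l$. Let $g=(g_1,\dots,g_n)$ be a transcendence basis in $A_m$, with $m\ge1$. Then $A_{nm+3}$ spans $K$ over $k(g)$, and $A$ has level at most $Cm$. Moreover, $A_{nm+3}$ contains a \emph{test element}, that is, a nonzero element lying in every nonzero $\varphi$-stable ideal. The growth condition on $\dim A_m$ is not needed here.
\end{lemma}

\begin{proof}
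Let $\mathfrak a\ne0$ be a stable ideal, and choose finitely many $x_i\in\mathfrak a$ spanning $K$ over $k(g)$. For $Q=q^j$, the elements $bg^\alpha x_i$ with $b\in k$ and $0\le\alpha_l<Q$ span $K$ over $k(g)^Q$. Their images under $\varphi^j$ span $K$ over $k(g)$, and lie in $\mathfrak a\cap A_{nm+3}$ for large $j$. Taking $\mathfrak a=A$ gives the first claim. The second follows, since $A_{npm}\cap k(g)$ spans $k(g)$ over $k(g)^p$. Finally, nonzero stable ideals are closed under finite intersections, and each meets the finite dimensional space $A_{nm+3}$ nontrivially. Hence so does their intersection.
\end{proof}

\begin{lemma}\label{lem:expand}
Let $A$ be normalised, let $m\ge1$, and let $s_j\in A_m$ be a basis of $K$ over $K^p$. Write $f=\sum\lambda_j(f)^ps_j$. There is a nonzero $D\in A_{Cm}$ such that
$$\lambda_j(D^{-2}A_l)\subset D^{-2}A_{l/p+Cm}\qquad\text{for all }l.$$
Consequently every $f\in A_l$ has an expansion
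$f=\sum f_{\mathbf j}^{\,q}\,s_{j_0}s_{j_1}^p\cdots s_{j_{e-1}}^{q/p}$
with $f_{\mathbf j}\in D^{-2}A_{l/q+Cm}$.
\end{lemma}

\begin{proof}
Put $D:=\det\theta(s_is_j)\ne0$. Since $\theta(fs_i)=\sum_j\lambda_j(f)\theta(s_is_j)$, Cramer's rule gives $\lambda_j(A_l)\subset D^{-1}A_{l/p+Cm}$. Now use $\lambda_j(D^{-2}f)=D^{-1}\lambda_j(D^{p-2}f)$ and iterate.
\end{proof}

\subsection{Degenerations along Abhyankar valuations}\label{subsec:gr}
Let $\nu$ be a Krull valuation with value group $\Gamma$, and let $K_\nu$ be the fraction field of $\gr_\nu K$. Elements of $K$ are \emph{$\nu$-independent} if their initial forms are algebraically independent over $k$. We call $\nu$ \emph{Abhyankar} if there are $n$ such elements. This property passes to subfields of $K$. It implies that $\Gamma$ and the residue field extension are finitely generated.

Let $\nu$ be Abhyankar. Then $\gr_\nu K$ has a homogeneous basis of $p^d$ elements over its $p$-th powers, one of them being $1$. Lifts of these elements form a $\nu$-orthogonal basis of $K/K^p$. The coordinate $\lambda_0$ of $1$ is a trace with $a(\nu,\lambda_0)=0$. Since $\theta=\lambda_0(h\,\cdot)$ for some $h$, the supremum defining $a(\nu)\in\Gamma\otimes\Q$ is attained. Define $\bar\theta(\ini f):=\ini(\theta f)$ if $f$ attains it, and $\bar\theta(\ini f):=0$ otherwise. This is a trace on $K_\nu$. It makes $G:=\gr_\nu A$, filtered by $G_m:=\gr_\nu A_m$, a trace algebra of defect $\le\kappa$. The \emph{level of $\nu$} is the level of $G$. If it is at most $m$, then $\bar\theta(G_m)\neq0$, so
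\begin{equation}\label{eq:attained}
a(\nu)=\max_{f\in A_m,\ \theta f\ne0}\frac{\nu(f)-p\,\nu(\theta f)}{p-1}.
\end{equation}

The algebra $G$ is \emph{graded}: it and all the $G_m$ are graded by a lattice, and $\bar\theta$ maps weight $\gamma$ to weight $(\gamma-\gamma_0)/p$ for a fixed $\gamma_0$. For a valuation $u$ of a graded trace algebra, put $u^h(\sum x_\gamma):=\min u(x_\gamma)$. This is a valuation with $a(u^h)\le a(u)$, and it is Abhyankar if $u$ is. We call $u$ \emph{homogeneous} if $u=u^h$.

If $u$ is an Abhyankar valuation of $K_\nu$, then $f\mapsto(\nu(f),u(\ini f))$ is an Abhyankar Krull valuation $(\nu,u)$, with the lexicographic order. Its graded algebra is $\gr_{u^h}G$, and its log discrepancy is $(a(\nu),a(u^h))$.

\section{Valuations and Log Discrepancies}

In this section we construct valuations from filtrations, compare valuations using elements of bounded degree, and move Abhyankar valuations in rational cones.

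\subsection{Valuations from filtrations}
A \emph{filtration} on a $k$-algebra $A$ is a function $F:A\to\R\cup\{\infty\}$ with $F(0)=\infty$, $F\ge0$ on $k$, $F(x+y)\ge\min\{F(x),F(y)\}$ and $F(xy)\ge F(x)+F(y)$. Put $F^\infty(x):=\lim F(x^j)/j\ge F(x)$.

\begin{proposition}\label{prop:shilov}
Let $A$ be a $k$-algebra with fraction field $K$, stable under a $q^{-1}$-linear map $\varphi\ne0$. Let $F$ be a filtration such that
$$qF(\varphi x)\ge F(x)-(q-1)a\qquad(x\in A)$$
for some real number $a$. Let $b$ be a test element with $F^\infty(b)<\infty$. Then there is a valuation $u\ge F$ with $u(b)=F^\infty(b)$ and $a(u,\varphi)\le a$.
\end{proposition}

\begin{proof}
The semivaluations $u\ge F$ form a compact space, and $F^\infty(x)=\min_uu(x)$ by \cite[Theorems~1.2.1 and~1.3.1]{Berkovich}. By Zorn's lemma there is a minimal closed subset $\Sigma$ on which all these minima are attained.

We claim that $q\,u(\varphi x)\ge u(x)-(q-1)a$ for all $u\in\Sigma$ and $x\in A$. Otherwise there are $x\in A$, $a'>a$ and a nonempty open $U\subset\Sigma$ such that, with $h:=\varphi(x)$,
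$$u(h)<\infty\quad\text{and}\quad u(x)>q\,u(h)+(q-1)a'\qquad(u\in U).$$
By minimality there is $g\in A$ with $F^\infty(g)<\infty$ such that $\Sigma_g:=\{u\in\Sigma:u(g)=F^\infty(g)\}$ lies in $U$. Put $y:=xh^{q-2}$. Since $\varphi(h^2y)=h^2$, for $Q=q^j$ we have
$$\varphi^j\bigl(g^{lQ}h^2y^{(Q-1)/(q-1)}\bigr)=g^lh^2 .$$
Applying the hypothesis $j$ times and letting $j\to\infty$ gives
$$F^\infty(g^lh^2)\ge F(g^lh^2)\ge\frac{F^\infty(g^{l(q-1)}y)}{q-1}-a .$$
Subtract $lF^\infty(g)$ and let $l\to\infty$. By compactness,
$$2\min_{\Sigma_g}u(h)\ge\frac1{q-1}\min_{\Sigma_g}u(y)-a\ge2\min_{\Sigma_g}u(h)+a'-a.$$
This contradiction proves the claim.

Choose $u\in\Sigma$ with $u(b)=F^\infty(b)$. By the claim, the ideal $\{u=\infty\}$ is $\varphi$-stable. It does not contain $b$, so it is zero. The inequality extends to $K$ by clearing denominators.
\end{proof}

\subsection{Comparison and approximation}
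For the rest of this section, $A$ is normalised. If $a(v)<\infty$ and $m\ge1$, we measure the failure of \eqref{eq:attained} by
$$\loss_v(m):=a(v)-\max_{f\in A_m,\ \theta f\ne0}\frac{v(f)-p\,v(\theta f)}{p-1}\ge0 .$$

\begin{lemma}\label{lem:distance}
There is $C_0=C_0(p,d)\geq2$ such that, for $m\ge1$ and valuations $v,w$ of finite log discrepancy,
$$\dist(v,w)\le C\Bigl(|v-w|_{C_0m}+\frac{\loss_v(m)+(a(w)-a(v))_+}{m}\Bigr).$$
In particular $\|w\|\le C(|w|_{C_0}+a(w)_+)<\infty$.
\end{lemma}

\begin{proof}
Put $\eta:=\loss_v(m)$. Take $f_0\in A_m$ attaining it, and put $h:=f_0/\theta(f_0)^p$. For $s\ne0$, the map $\pi_s(f):=s\,\theta(hf/s)^p$ is a $K^p$-linear projection onto $K^ps$, and $v(\pi_sf)\ge v(f)-(p-1)\eta$. Start with a basis of $K/K^p$ in $A_1$ and run the Gram--Schmidt process with these projections. We obtain a basis $s_j$ such that
$$v(\lambda_j(f)^ps_j)\ge v(f)-C\eta\qquad(f\in K).$$
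The process uses boundedly many field operations and applications of $\theta$. After clearing denominators by a $p$-th power, we therefore have $s_j\in A_{Cm}$.

Let $f\in A_l$ with $l\ge m$, and choose $q$ with $l\le qm\le pl$. In the expansion of Lemma~\ref{lem:expand}, each term has $v$-value at least $v(f)-Cq\eta$. For a suitable $C_0$, its values under $v$ and $w$ differ by at most $Cqm|v-w|_{C_0m}$. Hence
$$w(f)\ge v(f)-Cl\bigl(|v-w|_{C_0m}+\eta/m\bigr).$$
Taking powers of $f$ removes the condition $l\ge m$. The opposite bound follows by symmetry, because $f_0$ shows that $\loss_w(m)\le\eta+a(w)-a(v)+Cm|v-w|_{C_0m}$. For the last assertion take $v=0$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $a(v)<\infty$, $m\ge1$ and $\eta>0$. There is an Abhyankar valuation $w$ with $w=v$ on $A_m$ and $a(w)\le a(v)+4d\eta$.
\end{lemma}

\begin{proof}
We first construct an almost orthogonal $p$-basis. Every $K^p$-linear functional on $K$ has the form $\theta(y\,\cdot)^p$, so it is continuous. Thus every $K^p$-subspace is closed. Given a field $K^p\subset E\subsetneq K$ and $\eta'>0$, we can therefore find $z\notin E$ with $v(z-b)\le v(z)+\eta'$ for all $b\in E$. Let $\beta$ be algebraic of degree $<p$ over the completion of $E$. Its conjugates are equidistant from $z$, because $z^p\in E$. Averaging them gives $v(z-\beta)\le v(z)+\eta'$, and hence $v(z-\beta)\le\min\{v(z),v(\beta)\}+\eta'$. Factoring polynomials, we get
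$$v\Bigl(\sum_{j<p}b_jz^j\Bigr)\le\min_jv(b_jz^j)+(p-1)\eta'\qquad(b_j\in E).$$
Repeating this $d$ times and multiplying by $p$-th powers gives a $p$-basis $z_1,\dots,z_d\in A$ such that
$$f=\sum_\alpha\lambda_\alpha(f)^pz^\alpha,\qquad v(\lambda_\alpha(f)^pz^\alpha)\ge v(f)-\eta .$$
Write $\theta=\lambda_0(h_1h_2^{-1}\cdot)$ with $h_i\in A$. By Lemma~\ref{lem:expand}, for large $l$ the space $W:=D^{-2}A_l$ is stable under all $\lambda_\alpha$. We may assume that it contains $A_m$, the $z_i$ and the $h_i$, and that $S:=k[W]$ has fraction field $K$.

The semivaluations $u$ on $S$ with $u\ge v$ on $W$ form a Weierstrass domain $\mathcal M$ in $(\operatorname{Spec}S)^{\rm an}$. Put $F:=\min_{\mathcal M}u$. The Shilov boundary of an affinoid space of pure dimension $n$ is finite, and its points have Abhyankar rank $n$; see \cite[\S2.4]{Berkovich} and \cite{Poineau}. Thus the Shilov points of $\mathcal M$ are Abhyankar valuations of $K$. One of them, say $w$, equals $v$ on $W$. Indeed, otherwise choose for each Shilov point an element of $W$ on which it exceeds $v$. The product of these elements has $F>v$, although $v\in\mathcal M$.

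Let $\Phi=\sum\Phi_\beta T^\beta:K\to K[[T]]$ be the Taylor homomorphism with $z_i\mapsto z_i(1+T_i)$. For $f\in W$, the identity $\Phi(f)=\sum_\alpha\Phi(\lambda_\alpha f)^pz^\alpha(1+T)^\alpha$ expresses $\Phi_\beta f$ as an integral combination of terms $\Phi_\gamma(\lambda_\alpha f)^pz^\alpha$ with $p\gamma\le\beta$. Induction on $|\beta|$ gives $\Phi_\beta f\in S$ and
$$u(\Phi_\beta f)\ge v(f)+2\eta-3\eta|\beta|\qquad(u\in\mathcal M,\ \beta\ne0).$$
Hence $f\mapsto\min_\beta(u(\Phi_\beta f)+4\eta|\beta|)$ again belongs to $\mathcal M$. For $\delta_i:=z_i\partial/\partial z_i$ we deduce $F(\delta_if)\ge F(f)-4\eta$ on $S$. Choose $g\in S$ whose minimum on the Shilov boundary is attained only at $w$. Applying the inequality to $g^{pj}f$ with $j$ large gives $w(\delta_if)\ge w(f)-4\eta$. Since $\lambda_0(f)^p=\prod_i(1-\delta_i^{p-1})f$, we obtain $a(w,\lambda_0)\le4d\eta$. As $a(v,\lambda_0)\ge0$ and $w(h_i)=v(h_i)$, the lemma follows from \eqref{eq:twist}.
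\end{proof}

\subsection{Rational cones}
A rational linear form has \emph{height} $\le H$ if the numerators and denominators of its coefficients are at most $H$ in absolute value.

\begin{lemma}\label{lem:cones}
Suppose $\dim A_l\le cl^n$ for $l\ge1$. For each $m\ge1$ there is $H\le(2cm)^C$ with the following property. Let $\nu$ be a Krull valuation, let $g_1,\dots,g_n\in A_m$ be $\nu$-independent, and put $t:=(\nu(g_i))_i$. Let
$$\sigma:=\{t'\in\R^n:\ \ell(t')\ge0\text{ for all $\ell$ of height $\le H$ with }\ell(t)\ge0\}.$$
There are forms $\ell_a$ and $\ell_f$, for $0\ne f\in A_m$, of height $\le H$, with $a(\nu)=\ell_a(t)$ and $\nu(f)=\ell_f(t)$. For every $t'\in\sigma$ there is a valuation $w$ such that the $g_i$ are $w$-independent and
$$a(w)=\ell_a(t'),\qquad w(f)=\ell_f(t')\quad(0\ne f\in A_m).$$
If $t'\in\Z^n$, then $jw$ is $\Z$-valued for some integer $1\le j\le H$.
\end{lemma}

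\begin{proof}
By Lemma~\ref{lem:adjoint}, there is $m_1=Cm\ge2$ such that every Krull valuation for which $g$ is independent has level $\le m_1$, and such that $E:=[K:k(g)]\le\dim A_{m_1}$. Put $m_2:=E^2m_1$. Counting monomials shows that each nonzero $f\in A_{m_2}$ satisfies an irreducible equation $P(g,f)=0$ of degree at most $Ccm_2^n$. Two of its terms, involving different powers of $f$, have minimal $\nu$-value. Equating their values gives $\nu(f)=\ell_f(t)$, with $\ell_f$ of height polynomial in $cm$.

Take $H$ large, but polynomial in $cm$, and let $t'\in\sigma$. Let $w_1,\dots,w_r$, with $r\le E$, be the extensions to $K$ of the monomial valuation of $k(g)$ with weights $t'$. The same two terms of $P$ are minimal for the weights $(t',\ell_f(t'))$. By the Newton polygon, $w_j(f)=\ell_f(t')$ for some $j$ depending on $f$. Also $\ell_{ff'}(t')=\ell_f(t')+\ell_{f'}(t')$ whenever $f,f',ff'\in A_{m_2}$, because this relation holds at $t$.

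Suppose that for every $j$ there is $f_j\in A_{m_1}$ with $w_j(f_j)\ne\ell_{f_j}(t')$. The $r$ linear forms $(e_i)\mapsto\sum_ie_i(w_j(f_i)-\ell_{f_i}(t'))$ are then nonzero, so they are all nonzero at some point of $\{0,\dots,r\}^r$. The element $\prod f_i^{e_i}\in A_{m_2}$ contradicts the previous paragraph. Hence a single $w=w_j$ works on all of $A_{m_1}$. By \eqref{eq:attained}, the element of $A_{m_1}$ computing $a(\nu)$ also computes $a(w)$, which gives $\ell_a$. Finally, the ramification index of $w$ over $k(g)$ is at most $E$.
\end{proof}

\begin{corollary}\label{cor:move}
Fix $m\geq1$ and $g_1,\dots,g_r\in A$.
\begin{enumerate}
\item Let $w$ be Abhyankar, let $u$ be an Abhyankar valuation of $K_w$, and suppose the $g_i$ are $(w,u)$-independent. For small $\tau>0$ there is an Abhyankar valuation $w_\tau$, for which the $g_i$ are independent, with
$$w_\tau(f)=w(f)+\tau u(\ini f)\quad(0\neq f\in A_m),\qquad a(w_\tau)\le a(w)+\tau a(u).$$
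\item Let $w_j$ be a sequence of Abhyankar valuations of bounded level and bounded norm, for which the $g_i$ are independent. After passing to a subsequence, there are Abhyankar valuations $w_j'$, for which the $g_i$ are independent, such that $|w_j-w_j'|_m+|a(w_j)-a(w_j')|\to0$ and the numbers $a(w_j')$ and $w_j'(f)$, for $0\ne f\in A_m$, lie in a fixed finite set.
\end{enumerate}
\end{corollary}

\begin{proof}
Complete the $g_i$ to an independent transcendence basis, enlarge $m$, and apply Lemma~\ref{lem:cones}. In (1) take $t'=w(g)+\tau u(\ini g)$. In (2) the bases depend on $j$ but have bounded degree. We may assume that the cone $\sigma$ is independent of $j$ and that the weights converge. Take $t'$ to be their limit.
\end{proof}

\begin{remark}\label{rem:hom}
If $A$ is graded and the $g_i$ are homogeneous, then the valuation $w$ of Lemma~\ref{lem:cones} is homogeneous. Indeed, the $k_0$-points of the grading torus form a divisible group which permutes $w_1,\dots,w_r$, and hence fixes each of them. Thus Corollary~\ref{cor:move} produces homogeneous valuations from homogeneous data.
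\end{remark}

\section{Fibrations with Bounded Generic Fibre}

We now separate the directions in which a trace algebra is bounded from those in which it is very positive. The field $L$ below is the function field of the base of the resulting fibration. The base is as positive as we wish in terms of the size $c$ of the fibre.

\begin{proposition}\label{prop:fibration}
For every function $N:[1,\infty)\to[1,\infty)$ there is a finite set $\mathcal E\subset[1,\infty)$ with the following property. Let $A$ be normalised, of defect $\le\kappa\le1$. There are $c\in\mathcal E$ and a field $k\subset L\subset K$, algebraically closed in $K$, such that the following hold with $B_m:=L\cdot A_m$, $B:=\bigcup B_m$, $s:=\trdeg(K/L)$ and $N:=N(c)$.
\begin{enumerate}
\item $A_{1/c}\subset L$, and $\dim_LB_m\le cm^s$ for $m\ge1$.
\item If $L=K$, then $A$ has level at most $1/N+2\kappa$.
\item For some nonzero $y_1\in B_c$, the pair $(B,\theta(y_1\cdot))$ is a trace algebra over $L$ of defect $\le c$.
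\item For all large $q=p^e$ there is a nonzero $y\in B_{q/N}$ with $\theta^e(yB_{qm})\subset B_{m+1/N+2\kappa}$ for all $m$.
\item Suppose $A=\bigoplus_{j\ge0}R_j$ is a graded ring with $A_m=\bigoplus_{j\le Mm}R_j$ for some $M\le N$, and that $L/k$ is not algebraic. Then there is a nontrivial valuation $u$, trivial on $L$ and nonnegative on $A$, with $a(u)<\infty$ and $a(u)\le\|u\|/N$. Here the norm is computed on $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a $p$-basis $z_1,\dots,z_d\in A_1$, and a smooth $k_0$-variety $Y$ with function field $K$ on which the $z_i$ are \'etale coordinates. Embed $K$ in an algebraically closed field $\Omega$ of infinite transcendence degree, and let $x\in Y(\Omega)$ be the resulting point. Tensor products are over $k_0$ unless indicated. Elements of $K\otimes\Omega$ are regular at every point of $Y(\Omega)$ that is generic over $k_0$.

For integers $m\ge1$, let $W_m(\tau)\subset A_m\otimes\Omega$ consist of the elements of order at least $\tau m$ at $x$. This subspace is defined over $K$. Let $Z(\tau)$ be the germ at $x$ of the common zero set of all $W_m(\tau)$. It increases with $\tau$. Fix integers $1=t_0<\dots<t_{d+1}$, each sufficiently large in terms of the previous one and the function $N$. For some consecutive pair $t<T$ the germs $Z(t)$ and $Z(T)$ have the same dimension $s$. Let $Z\subset Y_\Omega$ be a common component of that dimension.

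Let $(\cO,I)$ be the local ring of $Z$, of dimension $r:=d-s$. Let $\mathfrak P$ be the ideal of the image of $Z$ in $Y_K$, and put $\mu:=\length(\cO/\mathfrak P\cO)$. The constants $c,c_1,c_2$ below depend only on $t$, $p$ and $d$.

\step{Step 1: Differentiation.}
By Lemma~\ref{lem:expand}, Hasse derivatives in $z$ of order less than $q$ map $A_m$ into $D^{-2q}A_{m+Cq}$. Let $f\in W_m(\tau)\cap(A_m\otimes K)$, and apply a Hasse derivative of order less than $j$ in the variables of both factors. Up to a power of $D$, the result lies in $A_{m+Cj}\otimes K$, and it has order at least $\tau m-j$ at $x$. It therefore vanishes on $Z$ if $\tau m-j\ge t(m+Cj)$. The Zariski--Nagata theorem over the perfect field $k_0$ gives
\begin{equation}\label{eq:diff}
W_m(\tau)\subset\mathfrak P^j\cO\qquad\text{if }j(1+Ct)\le(\tau-t)m .
\end{equation}

Since $Z$ is a component of $Z(T)$, finitely many $f_i\in W_{m_1}(T)\cap(A\otimes K)$ generate an $I$-primary ideal $\mathfrak c$, for some $m_1$. By \eqref{eq:diff}, $\mathfrak c\subset I^{2N'm_1}$, where the integer $N'$ is as large as we wish in terms of $t$.

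\step{Step 2: The degree of $Z$.}
Let $g_1,\dots,g_s\in A_l\otimes\Omega$ be algebraically independent on $Z$. Some $A_{m_2}$ spans $\cO/\mathfrak c$ over $\Omega(g)$, so $A_{m_2+jm_1}$ spans $\cO/\mathfrak c^j$. Hence $A_m$ spans $\cO/I^{N'm}$ over $\Omega(g)$ for large $m$. Multiplying by monomials in $g$, we find for every ideal $\mathfrak q\supset I^{N'm}$ that
\begin{equation}\label{eq:count}
\dim_\Omega\operatorname{im}(A_{2m}\otimes\Omega\to\cO/\mathfrak q)\ge\length(\cO/\mathfrak q)\,[\Omega(Z):\Omega(g)]\,\frac{(m/l)^s}{s!}.
\end{equation}
Take $\mathfrak q=(\mathfrak P\cO+I^{N'})^m$. By \eqref{eq:diff} it contains $W_{2m}(Ct)$, so the left side is at most $(Ctm)^d$. The multiplicity of $\mathfrak P\cO+I^{N'}$ is at least its colength, which is at least $\min\{\mu,N'\}$. Letting $m\to\infty$ gives
$$\min\{\mu,N'\}\,[\Omega(Z):\Omega(g)]\le c_1l^s .$$
We may take $l=1$ and assume $N'>c_1$, so $\mu\le c_1$.

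Say that a subvariety $Z'$ through a generic point has \emph{degree} $\le\delta$ if $[\Omega(Z'):\Omega(g)]\le\delta l^{\dim Z'}$ for all integers $l\ge1$ and all transcendence bases $g$ of $\Omega(Z')$ taken from $A_l\otimes\Omega$. We have shown that $Z$ has degree $\le c_1$.

\step{Step 3: The fibration.}
Let $x'\in Z(\Omega)$ be generic over the algebraic closure of $K$. It is generic on $Y$ over $k_0$. Let $Z'\ni x'$ have degree $\le N'$ and dimension $s'\ge1$. Suppose that some $f_i$ does not vanish on $Z'$. Together with the $m_1$-th powers of $s'-1$ general linear forms in $z-z(x')$, it forms a system of parameters on $Z'$ at $x'$ of multiplicity at least $2N'm_1^{s'}$. This exceeds the degree of the map they define, which is impossible. Since the $f_i$ cut out $Z$ near $x'$, we get $Z'\subset Z$.

So $Z$ is the largest subvariety of degree $\le N'$ through $x'$. As $x$ and $x'$ are conjugate over $k_0$, there is also a largest one through $x$. It has dimension $s$ and contains $Z$, so it equals $Z$. Thus the field of definition $K_Z$ of $Z$ lies in the perfect closures of both $K=k_0(x)$ and $k_0(x')$. The second inclusion gives $\trdeg(K_Z/k_0)=r$. The first then shows that $x$ is generic on $Z$ over $K_Z$.

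The geometric multiplicity $\mu$ is a power of $p$. By MacLane's criterion, each Frobenius base change followed by reduction lowers it until it reaches $1$. Hence $K_Z\subset K^{1/\mu}$. Let $L$ be the algebraic closure of $K_Z^\mu$ in $K$. Then $Z$ is the reduced geometric generic fibre of $K/L$, and $L$ consists of the elements of $K$ that are constant on $Z$. If $f\in A_{1/t}$, then $(f-f(x))^t\in W_1(t)$, so $f\in L$. In particular $k\subset L$.

Since $Z$ is defined over $L^{1/\mu}$, the geometric multiplicity of $K/L$ is at most $\mu^d$. Thus $[K:L(g)]\le c_1^{d+1}l^s$ for every transcendence basis $g$ in $B_l$. Let $B_l^j$ be the span of the products of $j$ elements of $B_l$. Noether normalisation gives $\dim_LB_l^j\le(c_1^{d+1}l^s+o(1))j^s/s!$. The elements $f^qz^\alpha$, with $f$ in an $L$-basis of $B_l$ and $0\le\alpha_i<q$, are independent over $L^q$. Therefore
$$q^d\dim_LB_l\le q^r\dim_LB_l^{(d+1)q}.$$
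Letting $q\to\infty$ proves (1).

If $L=K$, then $Z=\{x\}$. For large $q$ and $m=\lceil dq/N'\rceil$, Step~2 shows that $A_m$ spans $\cO/I^{[q]}=K\otimes_{K^q}\Omega$. So $A_m$ spans $K$ over $K^q$. Applying $\theta^{e-1}$ shows that $A_{pm/q+2\kappa}$ spans $K$ over $K^p$, which proves (2).

\step{Step 4: Degeneration of the base.}
Let $\zeta_1,\dots,\zeta_r$ be a $p$-basis of $L$. The completion of $K\otimes L$ along the diagonal is $K[[\xi]]$, with $\xi_i=1\otimes\zeta_i-\zeta_i\otimes1$. Order monomials by total degree and then lexicographically. Let $G_m\subset K[\xi]$ be spanned by the lowest terms of the elements of $A_m\otimes L$, and put $G:=\bigcup G_m$. The coefficients of each $\xi^\alpha$ in $G_m$ form an $L$-subspace of $B_m$, equal to $B_m$ for $\alpha=0$.

The tensor product of $\theta$ and the trace of $d\zeta_1\wedge\dots\wedge d\zeta_r$ on $L$ acts by
$$\theta'(f\xi^\alpha)=\theta(f)\,\xi^{(\alpha+\mathbf 1)/p-\mathbf 1},$$
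where $\mathbf 1=(1,\dots,1)$ and fractional monomials are zero. Hence $\theta'(G_{pm})\subset G_{m+\kappa}$.

Apply \eqref{eq:count} with $\mathfrak q=I^{N'm}$ and use (1). For large $m$, at least $(N'm)^r/c_2$ exponents $\alpha$ with $|\alpha|<N'm$ occur in $G_{2m}$. For each $i$, one of them has $l_i:=\alpha_i\ge N'm/2c_2$. Hasse derivatives in the second factor preserve $A_{2m}\otimes L$ and act as Hasse derivatives in $\xi$. Using one to remove the other variables, we obtain a nonzero element $b_i\xi_i^{l_i}\in G_{2m}$.

Choose $0\ne b\in A$ with all $b\zeta_i\in A$, so that $b\xi_i\in G$. Put $y_{(j)}:=b^{\sum l_i}\prod b_i^{\lceil j/l_i\rceil}$. Then for all large $j$,
\begin{equation}\label{eq:long}
y_{(j)}\xi^\alpha\in G_{j/N''}\qquad\text{whenever }|\alpha|\le j,
\end{equation}
where $N''$ is as large as we wish in terms of $t$.

Put $y:=y_{(dpq)}$ with $q$ large. Applying $\theta'^e$ to $y\xi^{(q-1)\mathbf 1}B_{qm}$ proves (4). Choose $f\in A_{dq}$ with $y_1:=\theta^e(yf)\ne0$. Applying $\theta'^e$ to $yf\xi^{(pq-1)\mathbf 1}$ gives $y_1\xi^{(p-1)\mathbf 1}\in G_C$. Applying $\theta'$ to $y_1\xi^{(p-1)\mathbf 1}B_{pm}$ proves (3).

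\step{Step 5: The graded case.}
The $\mathbb G_m$-orbit of $x$ has degree $\le M\le N'$, so it lies in $Z$. Thus $L$ has weight zero, and $G$ is graded by the weight and by $\alpha$. Define a filtration on $G$ by
$$F(f):=\sup\{j\in\Z_{\ge0}:\ f\xi^\alpha\in G\text{ whenever }|\alpha|\le j\}.$$
Since $\theta'(f)\xi^\beta=\theta'(f\xi^{p\beta})$, we have $pF(\theta'f)\ge F(f)-(p-1)$.

We claim that $F^\infty(f)<\infty$ for $f\ne0$. Passing to the top component, we may assume that $f$ is homogeneous. Suppose $l\le j\le F(f^l)$. The spaces $f^l\xi^\alpha B_l$ with $|\alpha|\le j$ lie in $G_{O(l)}$, have $\xi$-degree $O(j)$, and have total dimension at least $j^rl^s/(r!\,s!)$. On the other hand, $k\otimes L$ has $L$-dimension $O(j^{d-n})$ modulo $(\xi)^{O(j)}$. So this part of $G_{O(l)}$ has dimension $O(l^nj^{d-n})$. As $s<n$, we get $j=O(l)$, which proves the claim.

Lemma~\ref{lem:adjoint}, applied over $L$ with $\xi$-degrees added to the filtration, gives a test element of $G$. Proposition~\ref{prop:shilov} yields a valuation $u'\ge F$ of $K(\xi)$, trivial on $L$, with $a(u',\theta')\le1$. Let $u:=u'|_K$. The formula for $\theta'$ gives $a(u)+\sum u'(\xi_i)\le1$. By \eqref{eq:long}, $u(y_{(j)})\ge j$ and $u'(\xi_i)\ge-u(y_{(j)})/j$. Hence
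$$a(u)\le(d+1)\,u(y_{(j)})/j\le(d+1)\|u\|/N'',$$
which proves (5).
\end{proof}

\section{Valuations of Linear Level}

The following theorem is our substitute for resolution of singularities. Its constant does not depend on the volume of $A$.

\begin{theorem}\label{thm:linear}
Let $A$ be normalised, let $m\ge1$, and let $w$ be an Abhyankar valuation. There is an Abhyankar valuation $w'$ of level at most $Cm$ with $w'=w$ on $A_m$ and $a(w')\le a(w)$. If $A$ is graded and $w$ is homogeneous, then $w'$ can be chosen homogeneous.
\end{theorem}

The proof is by induction on $n$, with $d$ fixed. The next proposition supplies a direction in which a valuation of large level can be moved without raising its log discrepancy.

\begin{proposition}\label{prop:thin}
Assume Theorem~\ref{thm:linear} for $n\le n_0$. For every $C'\ge1$ there are $\kappa_0\in(0,1]$ and $c_0\ge1$ with the following property. Let $A$ have level exactly $1$ and defect $\le\kappa_0$. Then there is a field $L\subsetneq K$, algebraically closed in $K$ and containing $A_{1/c_0}$, such that the following holds if $\trdeg(K/L)\le n_0$. For every $g\in A_{C'}\setminus L$ there is a $\Z$-valued Abhyankar valuation $u$, trivial on $L$, with
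$$u(g)<0,\qquad a(u)\le0,\qquad\|u\|\le c_0 .$$
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:fibration}. We write $c'$ for constants depending only on $c$, $C'$, $p$ and $d$. By choosing first $N(\cdot)$ and then $\kappa_0$, we can make $\delta:=1/N+2\kappa_0$ small in terms of such constants. In particular $\delta<1$, so $L\ne K$.

Take $q$ large and $y$ as in Proposition~\ref{prop:fibration}(4). Put $\varphi:=\theta^e(y\,\cdot)$ and $l:=\lceil q/N\rceil$. The filtration $F:=-\deg$ on the $L$-algebra $B$ satisfies the hypothesis of Proposition~\ref{prop:shilov} with $a=2\delta$. Let $J\in B_{d+3}$ be a test element for $\varphi$. For an integer $i\ge1$, put
$$b:=J^ly\in B_{Cl},\qquad h:=g^{il}b .$$

Let $E>-F^\infty(h)/l$, and choose $j$ with $h^j\in B_{Elj}$. For large integers $R$ put $m:=(E+C)ljR$. The elements $g^\nu b^{jR}$ with $0\le\nu\le iljR$ lie in $B_{m+O(1)}$. Multiply them by the monomials of degree $\le m$ in $s-1$ elements of $B_1$ which form a transcendence basis together with $g$. This gives
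$$\frac{im}{E+C}\cdot\frac{m^{s-1}}{(s-1)!}\le c\,(2m+O(1))^s,$$
so $i\le c'(E+C)$. We can therefore fix $i\le c'$ such that $F^\infty(h)\le-l-\deg b$.

Proposition~\ref{prop:shilov} gives a valuation $u_0\ge-\deg$, trivial on $L$, with $u_0(h)=F^\infty(h)$ and $a(u_0,\varphi)\le2\delta$. The choice of $i$ gives $u_0(g)\le-1/i$. Since $u_0(h)\le0$, we also have $u_0(y)\le c'l$. Thus $a(u_0)\le c'\delta$ by \eqref{eq:twist}.

Now rescale the trace algebra $(B,\theta(y_1\cdot))$ over $L$ by $\max\{c,C'\}$. It becomes normalised, and $g,y_1\in B_1$. By Lemma~\ref{lem:approx} and Theorem~\ref{thm:linear}, we may assume that $u_0$ is Abhyankar of level $\le C$, keeping $u_0(g)$, $u_0(y_1)$ and the bound $a(u_0)\le c'\delta$. Apply Lemma~\ref{lem:cones} with $m=C\ge C_0$. It gives a rational cone $\sigma$ on which $u(g)$ and $a(u)$ are linear forms $\ell_g$ and $\ell$. The triple $(\sigma,\ell_g,\ell)$ belongs to a finite set depending only on $c$ and $C'$.

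If $\ell$ were positive on the polyhedron $\sigma\cap\{\ell_g=-1\}$, its minimum there would be at least $1/c'$. For small $\delta$, the valuation $u_0$ excludes this. Hence $\sigma$ contains an integral point of size $\le c'$ with $\ell_g<0$ and $\ell\le0$. A bounded multiple of the corresponding valuation is $\Z$-valued, and its norm is at most $c'$ by Lemma~\ref{lem:distance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
The case $n=0$ is trivial, so assume the theorem in smaller dimensions. We prove the following by descending induction on $r$.
\begin{itemize}
\item[$(*_r)$] If $g_1,\dots,g_r\in A_m$ are $w$-independent, then $w'$ exists with the $g_i$ also $w'$-independent.
\end{itemize}
For $r=n$ take $w'=w$, by Lemma~\ref{lem:adjoint}. Let $r<n$. We may assume $m\ge C_0$. If $w$ vanishes on $A_m\setminus0$, then $a(w)\ge0$ and the trivial valuation works. So assume that it does not vanish there.

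Let $\mathcal S$ be the set of Abhyankar valuations $w'$ such that $w'=w$ on $A_m$, $a(w')\le a(w)$, and $g_1,\dots,g_r$ are $w'$-independent. Their norms are bounded, by Lemma~\ref{lem:distance}. Let $M$ be the infimum of their levels. We must show that $M\le Cm$, and may assume $M\ge m$.

Choose $w_r\in\mathcal S$ of level $\le2M$. For $i=r+1,\dots,n$ we construct $g_i\in A_{CM}$ and $w_i\in\mathcal S$ of level $\le CM$. Choose $g_i$ so that $g_1,\dots,g_i$ are $w_{i-1}$-independent, and put
$$\mathcal S_i:=\{w'\in\mathcal S:\ g_1,\dots,g_i\text{ are $w'$-independent},\ w'(g_j)=w_{i-1}(g_j)\text{ for }j<i\}.$$
By $(*_i)$, any element of $\mathcal S_i$ can be replaced by one of level $\le CM$ with the same value on $g_i$. By Corollary~\ref{cor:move}(2), the infimum of $w'(g_i)$ on $\mathcal S_i$ is therefore attained. Let $w_i$ be a minimiser of level $\le CM$.

The last valuation $w_n$ minimises $w'(g_i)$ on $\mathcal S_i$ for every $i>r$. Its level $M'$ is at least $M$, and all $g_i$ lie in $A_{C'M'}$ for some $C'=C'(p,d)$. Let $\kappa_0,c_0$ be given by Proposition~\ref{prop:thin} with $n_0=n-1$. Suppose that $M\ge\max\{1/\kappa_0,c_0\}\,m$.

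Apply that proposition to $G:=\gr_{w_n}A$, rescaled by $M'$. The field $L$ contains $\gr_{w_n}A_m$. This space has an element of nonzero weight, so $\trdeg(K_{w_n}/L)<n$. Let $i$ be the first index with $\ini g_i\notin L$. It exists because $L\ne K_{w_n}$, and $i>r$. We obtain an Abhyankar valuation $u$, trivial on $L$, with $u(\ini g_i)<0$ and $a(u)\le0$.

The elements $g_1,\dots,g_i$ are $(w_n,u)$-independent. Corollary~\ref{cor:move}(1) gives $w_\tau\in\mathcal S_i$ with $w_\tau(g_i)<w_n(g_i)$, a contradiction. This proves $(*_r)$, and $(*_0)$ is the theorem.

In the graded case, use homogeneous $g_i$ and homogeneous valuations throughout, replace $u$ by $u^h$, and apply Remark~\ref{rem:hom}.
\end{proof}

\section{A Uniform Izumi Inequality}

We show that a lower bound on integral valuations implies a linear lower bound on all valuations.

\begin{theorem}\label{thm:izumi}
For $c\ge1$ and $\varepsilon>0$ there is $\delta_0=\delta_0(p,d,c,\varepsilon)>0$ with the following property. Let $A$ be normalised, with $\dim A_m\le cm^n$ for $m\ge1$. Let $\psi$ be a real function on valuations of finite norm, with $\psi(\tau v)=\tau\psi(v)$ for $\tau\ge0$ and $|\psi(v)-\psi(w)|\le c\dist(v,w)$. Suppose that $a+\psi\ge\varepsilon$ on nontrivial $\Z$-valued Abhyankar valuations. Then
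$$a(v)+\psi(v)\ge\delta_0\|v\|\qquad\text{whenever }a(v)<\infty .$$
\end{theorem}

\subsection{Improving the loss}
An Abhyankar Krull valuation $\nu$ has \emph{slope $\le\lambda$ at $m$} if $a(u)\ge-\lambda|u|_m$ for every homogeneous Abhyankar valuation $u$ of $\gr_\nu A$. It then has slope $\le\lambda m'/m$ at every $m'\ge m$.

If $w$ has level $\le m$ and $\dist(v,w)\le\rho$, the obvious bound for $\loss_v(m)$ has order $m\rho$. A bound on the slope lets us gain any constant factor.

\begin{proposition}\label{prop:gain}
For $\lambda,\Lambda\ge1$ there is $m_*$ such that the following holds for $m\ge m_*$. Let $A$ be normalised, and let $w$ be Abhyankar, of level $\le m$ and slope $\le\lambda$ at $m$. Suppose $\dist(v,w)\le\rho$ and $a(v)\le a(w)+\lambda\rho$, with $\rho>0$. Then
$$\loss_v(Cm)\le m\rho/\Lambda .$$
The constant $C$ is independent of $\lambda$ and $\Lambda$.
\end{proposition}

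\begin{proof}
Put $\Lambda':=C\Lambda$, for a constant $C$ to be fixed at the end.

\step{Step 1: Refining $w$.}
Let $\nu$ be an Abhyankar Krull valuation with value group $\Gamma$, and put $G:=\gr_\nu A$. Each $\xi\in\operatorname{Hom}(\Gamma,\R)$ defines a homogeneous Abhyankar valuation of $G$. Its log discrepancy $a(\xi)$ is linear in $\xi$. If $u$ is homogeneous, subtracting $\xi$ on homogeneous elements gives a homogeneous valuation $u-\xi$, with $a(u-\xi)=a(u)-a(\xi)$. Given $m'$, write $|u|:=|u|_{m'}$ and $|u|^{\rm red}:=\min_\xi|u-\xi|$.

We construct a refinement $\nu$ of $w$ and numbers $m'\in[m,Cm]$ and $\lambda'\ge\lambda$, with $\lambda'$ bounded in terms of $\lambda$ and $\Lambda$. We require that $\nu$ has level $\le m'/C_0$ and slope $\le\lambda'$ at $m'$, and that
\begin{equation}\label{eq:rigid}
a(u)+2\lambda'|u|\ge\Lambda'\lambda'|u|^{\rm red}
\end{equation}
for all homogeneous Abhyankar $u$.

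Start with $(\nu,m',\lambda')=(w,C_0m,C_0\lambda)$. Suppose that \eqref{eq:rigid} fails. Let $\mu<\Lambda'\lambda'$ be the infimum of its left side subject to $|u|^{\rm red}=1$. By the slope condition the left side is at least $\lambda'|u|$, so $\mu>0$. By Lemma~\ref{lem:distance}, applied to $G$ rescaled by $m'/C_0$, a minimising sequence has bounded norm. By Theorem~\ref{thm:linear} and Corollary~\ref{cor:move}(2), the infimum is attained at a homogeneous $u_1$ of level $\le Cm'$.

The function $a+2\lambda'|\cdot|-\mu|\cdot|^{\rm red}$ is nonnegative and vanishes at $u_1$. Corollary~\ref{cor:move}(1) then shows that $(\nu,u_1)$ has slope $\le2\lambda'+\mu$ at $m'$. Replace $(\nu,m',\lambda')$ by $((\nu,u_1),Cm',C(2\lambda'+\mu))$. Since $|u_1|^{\rm red}\ne0$, the valuation $u_1$ is nontrivial on the residue field of $\nu$, so the rank of $\Gamma$ increases. The process stops after at most $n$ steps.

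By Lemma~\ref{lem:approx} and homogenisation, \eqref{eq:rigid} then holds for all homogeneous $u$. The slope condition for $\pm\xi$ gives $|a(\xi)|\le\lambda'|\xi|$.

\step{Step 2: The filtration induced by $v$.}
For $0\ne y\in A$ put $\chi(y):=v(y)-w(y)-2\rho\deg y$. Then $-3\rho\deg y\le\chi(y)\le-\rho\deg y$. Define a filtration on $G$ by
$$F(x):=\sup\Bigl\{\min_i\chi(y_i):\ x=\sum_i\ini_\nu y_i\Bigr\}.$$
For $0\ne x\in G_l$ we have $-3\rho l\le F(x)\le0$. If $\bar\theta(\ini_\nu y)\ne0$, then $w(y)-p\,w(\theta y)=(p-1)a(w)$. Using $p\deg\theta y\le\deg y+p$, we get in this case
\begin{equation}\label{eq:chi}
\chi(y)-p\,\chi(\theta y)\le v(y)-p\,v(\theta y)-(p-1)a(w)+2p\rho .
\end{equation}
So $F$ satisfies the hypothesis of Proposition~\ref{prop:shilov} with the constant $a':=(\lambda+4)\rho$.

Choose a homogeneous $f_0\in G_{m'}$ with $h:=\bar\theta(f_0)\ne0$, and put $f:=f_0/h^p$. Choose homogeneous $J_i\in G_{m'}$ whose weights form a basis of $\Gamma\otimes\R$ of maximal absolute determinant. Then $m'|\xi|\le n\max|\xi(J_i)|$ for all $\xi$. Let $J\in G_{Cm'}$ be a test element, and put
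$$x:=h^2J\prod J_i,\qquad b:=x^{p-1}f=f_0h^{p-2}\Bigl(J\prod J_i\Bigr)^{p-1}\in G_{Cm'} .$$
Proposition~\ref{prop:shilov} gives $u\ge F$ with $u(b)=F^\infty(b)\le0$ and $a(u)\le a'$. Each factor of $b$ has value at least $-Cm'\rho$, so $|u(J_i)|\le Cm'\rho$.

Choose $\xi$ with $\sigma:=|u^h|^{\rm red}=|u^h-\xi|$. Then $|\xi|\le C(\rho+\sigma)$. Applying \eqref{eq:rigid} to $u^h-\xi$ gives $\Lambda'\lambda'\sigma\le C\lambda'(\rho+\sigma)$. For large $\Lambda'$ this yields $\sigma\le C\rho/\Lambda'$. Since $\xi(f)=(p-1)a(\xi)$, we conclude that
$$u(f)\ge\xi(f)-(p+1)m'\sigma\ge-C\eta,\qquad\text{where }\eta:=\lambda'\rho+m'\rho/\Lambda' .$$

\step{Step 3: Lifting to $A$.}
We have $\bar\theta^e(x\,b^{(pq-1)/(p-1)})=x^pf$. Letting $e\to\infty$ gives
$$F(x^pf)\ge\frac p{p-1}F^\infty(b)-a'=p\,u(x)+\frac p{p-1}u(f)-a'\ge pF(x)-C\eta .$$
Write $x^pf=\sum\ini_\nu y_i$ with $\chi(y_i)\ge F(x^pf)-\rho$. Since $F(x^pf)\ge-Cm'\rho$, all $y_i$ lie in $A_{Cm'}$. Apply $\bar\theta$ to obtain $x=\sum\bar\theta(\ini_\nu y_i)$. By the definition of $F$, some $y=y_i$ has $\bar\theta(\ini_\nu y)\ne0$ and $\chi(\theta y)\le F(x)$. Now \eqref{eq:chi} gives
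$$v(y)-p\,v(\theta y)\ge(p-1)a(w)-C\eta\ge(p-1)a(v)-C\eta .$$
Thus $\loss_v(Cm)\le C\eta$. This is at most $m\rho/\Lambda$ once $\Lambda'/\Lambda$, and then $m_*$, are large enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:izumi}}
We may assume $\varepsilon\le1$ and $\|v\|=1$. Put $\delta:=a(v)+\psi(v)$. Note that $a(v)\ge-C$ and $|\psi(v)|\le c$.

\step{Step 1: Dirichlet approximation.}
We claim that there are $C_1=C_1(p,d)$ and positive constants $c_1,\varepsilon_1$, depending also on $c$ and $\varepsilon$, such that
\begin{equation}\label{eq:dirichlet}
\delta+c_1\frac{\loss_v(m)}m\ge\varepsilon_1m^{-C_1}\qquad(m\ge1).
\end{equation}
By Lemma~\ref{lem:approx} and Theorem~\ref{thm:linear}, there is an Abhyankar valuation $w$ of level $\le Cm$ with $w=v$ on $A_{C_0m}$ and $(a(w)-a(v))_+$ as small as we like. Apply Lemma~\ref{lem:cones} to $w$ in degree $Cm$. We get $t\in\R^n$, a cone $\sigma$ and a height $H\le(Ccm)^C$.

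Let $0<\gamma<1$ and $Q:=\lceil2nH^{n+2}/\gamma\rceil$. By Dirichlet's theorem there are an integer $1\le N_1\le Q^n$ and $t'\in\Z^n$ with $|N_1t-t'|_\infty\le1/Q$. A form of height $\le H$ that is negative at $t'$ is at most $-H^{-n}$ there, so it is negative at $t$. Hence $t'\in\sigma$. We obtain an integer $1\le N\le HQ^n$ and a $\Z$-valued Abhyankar valuation $w'$ with
$$|w'-Nv|_{C_0m}\le\gamma,\qquad a(w')\le Na(v)+2\gamma .$$
Lemma~\ref{lem:distance} gives $\dist(w',Nv)\le C(\gamma+N\loss_v(m)/m)$. Take $\gamma=\varepsilon/(Cc)$ with $C$ large. If $w'$ is nontrivial, then
$$\varepsilon\le a(w')+\psi(w')\le N\bigl(\delta+Cc\loss_v(m)/m\bigr)+\varepsilon/2,$$
which gives \eqref{eq:dirichlet}. If $w'$ is trivial, then $\dist(w',Nv)=N$, so $\loss_v(m)/m\ge1/C$. Since $\delta\ge-C-c$, inequality \eqref{eq:dirichlet} again holds for large $c_1$.

Letting $m\to\infty$ shows that $a+\psi\ge0$ on all valuations of finite log discrepancy.

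\step{Step 2: Contraction.}
We claim that there is $C_2=C_2(p,d)\geq2$ such that, for every $\Lambda\ge1$,
\begin{equation}\label{eq:contract}
\loss_v(C_2m)\le\frac{\loss_v(m)+m\delta}{\Lambda}\qquad\text{for }m\ge m_*(c,\Lambda).
\end{equation}
Put $\eta:=\loss_v(m)$. On Abhyankar valuations consider
$$\Psi(w):=a(w)+\lambda|w-v|_{C_0m},$$
where $\lambda=Cc$ with $C$ large. By Lemma~\ref{lem:approx}, $\inf\Psi\le a(v)$. Suppose $\Psi(w)\le a(v)+\gamma$ with $\gamma\ge0$. Step~1 gives
\begin{equation}\label{eq:lower}
a(w)\ge-\psi(w)\ge a(v)-\delta-c\dist(v,w),
\end{equation}
so $\lambda|w-v|_{C_0m}\le\gamma+\delta+c\dist(v,w)$. By Lemma~\ref{lem:distance} and the choice of $\lambda$,
$$\dist(v,w)\le C(\gamma+\delta+\eta/m).$$

Minimising sequences are therefore bounded. By Theorem~\ref{thm:linear} and Corollary~\ref{cor:move}(2), $\Psi$ has a minimiser $w$ of level $\le Cm$. For this $w$ we can take $\gamma=0$. By Corollary~\ref{cor:move}(1), it has slope $\le\lambda$ at $C_0m$. For every $\rho>C(\delta+\eta/m)$ we have $\dist(v,w)\le\rho$, and \eqref{eq:lower} gives $a(v)\le a(w)+\lambda\rho$. Proposition~\ref{prop:gain}, applied with $Cm$, $C\lambda$ and $C\Lambda$, gives \eqref{eq:contract}.

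\step{Step 3: Comparison of the two rates.}
We may assume $\delta\le1$, so that $\loss_v(1)\le Cc$. Take $\Lambda:=2C_2^{C_1}$ and $m_j:=m_*C_2^j$. By \eqref{eq:contract}, $\loss_v(m_j)\le Cc\Lambda^{-j}+m_j\delta$. Inserting this in \eqref{eq:dirichlet} gives
$$(1+c_1)\delta\ge C_2^{-C_1j}\bigl(\varepsilon_1m_*^{-C_1}-Ccc_12^{-j}\bigr).$$
The right side is positive for some $j$ depending only on $p,d,c,\varepsilon$. This proves the theorem.\qed

\section{Proof of the Boundedness Theorem}

We apply the preceding results to the anticanonical ring. Proposition~\ref{prop:thin} bounds its level. Theorem~\ref{thm:izumi} then forces the base of its fibration to be a point.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\omega$ be a nonzero top differential form of $K(X)/k_0$, and take $K_X=\operatorname{div}\omega$. Put $K:=K(X)(z)$, so that $n=\dim X+1$. Define
$$R_j:=H^0(X,-jK_X)z^j,\qquad A:=\bigoplus_{j\ge0}R_j,\qquad A_m:=\bigoplus_{j\le m}R_j .$$
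Since $-K_X$ is big, $A$ has fraction field $K$. Let $\theta$ be the trace of $\omega\wedge dz$. It sends $fz^{pj+p-1}$ to $\theta_\omega(f)z^j$ and kills the other monomials. The Cartier operator maps $\omega_X(pD)$ to $\omega_X(D)$ for every Weil divisor $D$. Taking $D=-(j+1)K_X$ gives $\theta(R_{pj+p-1})\subset R_j$. Thus $A$ is a trace algebra of defect $0$.

\step{Step 1: The $\varepsilon$-lc condition.}
Put $P:=-(K_X+\Delta)$. For a valuation $u$ of finite norm, define
$$\beta(u):=\inf\{u(fz^j)/j:\ j\ge1,\ 0\ne f\in H^0(X,\lfloor jP\rfloor)\},\qquad\psi(u):=|\beta(u)|-\beta(u).$$
Since $H^0(X,\lfloor jP\rfloor)z^j\subset R_j$, the function $\psi$ is $2$-Lipschitz. It vanishes if $u\ge0$ on $A$. We claim that
\begin{equation}\label{eq:elc}
a(u)+\psi(u)\ge\varepsilon
\end{equation}
for every nontrivial $\Z$-valued Abhyankar valuation $u$.

Suppose first that $u|_{K(X)}=i\ord_E$ with $i\ge1$. The log discrepancy of $E$ for $(X,\Delta)$ is $A_{X,\Delta}(E)=\ord_E(\omega)+1+\ord_E(P)$. As $P$ is nef and big, its asymptotic order of vanishing along $E$ is zero. Hence $\beta(u)=u(z)-i\ord_E(P)$. The formula for $\theta$ gives $a(u)\ge i(\ord_E(\omega)+1)+u(z)$, with equality if $u$ is homogeneous. Therefore
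\begin{equation}\label{eq:compare}
a(u)-\beta(u)\ge iA_{X,\Delta}(E)\ge\varepsilon,
\end{equation}
and the first inequality is an equality for homogeneous $u$.

Otherwise $u$ is a positive integral multiple of the order at a closed point of $\mathbb P^1_{K(X)}$. At a finite point $(a,\psi)=(1,0)$, and at infinity $(a,\psi)=(-1,2)$. This proves \eqref{eq:elc}.

\step{Step 2: Effective birationality.}
Let $M\ge1$ be the level of $A$, and rescale $A$ by $M$. Then $\psi$ becomes $(2/M)$-Lipschitz. Apply Proposition~\ref{prop:thin} with $n_0=n$ and $C'=1$. Since $A_1$ contains a transcendence basis, it is not contained in $L$. We get a nontrivial $\Z$-valued Abhyankar valuation $u$ with $a(u)\le0$ and $\|u\|\le C$. By \eqref{eq:elc}, $\varepsilon\le\psi(u)\le2C/M$. Hence $M\le C/\varepsilon$.

By Lemma~\ref{lem:adjoint}, the field $K$ is generated by the $R_i$ with $i\le M_1$, for an integer $M_1\le C/\varepsilon$. The degrees that occur have greatest common divisor one, so $R_j\ne0$ for all $j\ge M_1^2$. Take nonzero $s\in R_{M_1^2}$ and $s'\in R_{M_1^2+1}$. Then $K(X)$ is generated by the ratios $xs^i/s'^i$ with $x\in R_i$ and $i\le M_1$. Each of these is a ratio of two elements of $R_m$, for every $m\ge3M_1^3$. This proves (1), with $m_0=C\varepsilon^{-3}$.

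\step{Step 3: The base is a point.}
Apply Proposition~\ref{prop:fibration} to the rescaled algebra $A$, with a function $N$ to be chosen. After rescaling by $c$, the pair $(B,\theta(y_1\cdot))$ is a normalised trace algebra over $L$. By \eqref{eq:twist} and \eqref{eq:elc}, Theorem~\ref{thm:izumi} applies to it with the function $\psi(u)+u(y_1)/(p-1)$. We obtain $\delta(c)>0$, depending only on $p,d,c,\varepsilon$, such that
\begin{equation}\label{eq:final}
a(u)+\psi(u)\ge\delta(c)\|u\|
\end{equation}
for all $u$ trivial on $L$ with $a(u)<\infty$. Here the norm is computed on $B$, and it is finite by Lemma~\ref{lem:distance}.

Choose $N(c)$ larger than $1/\delta(c)$ and than the bound for $M$ in Step~2. The valuation of Proposition~\ref{prop:fibration}(5) would have $\psi=0$ and would contradict \eqref{eq:final}. Hence $L/k$ is algebraic. Since $X$ is normal and $H^0(X,\cO_X)=k$, we conclude that $L=k$ and $B=A$.

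\step{Step 4: Volume and thresholds.}
Proposition~\ref{prop:fibration}(1) now gives $\sum_{j\le m}\dim R_j\le cm^n$. For $j\ge m_0$ and $2j<i\le3j$ we have $\dim R_j\le\dim R_i$. Thus
\begin{equation}\label{eq:sections}
h^0(X,-jK_X)\le3^nc\,j^{\dim X}\qquad(j\ge m_0),
\end{equation}
which proves (2).

Let $E$ be a divisor over $X$. Let $u$ be the homogeneous extension of $\ord_E$ with $u(z)=\ord_E(P)$. Then $\beta(u)=0$, and the computation giving \eqref{eq:compare} shows that $a(u)=A_{X,\Delta}(E)$. Let $D=P+\frac1j\operatorname{div}f$ be effective. Then $\ord_E(D)=u(fz^j)/j\le\|u\|$. By \eqref{eq:final},
$$A_{X,\Delta}(E)\ge\delta(c)\ord_E(D).$$
This proves (3), with $t=\min_{c\in\mathcal E}\delta(c)$.
\end{proof}

\begin{corollary}\label{cor:bir}
Fix $p$, $d$ and $\varepsilon$. Every $X$ as in Theorem~\ref{thm:main} is birational over $k$ to a subvariety of bounded degree in a fixed projective space. This applies to the generic fibre of any $\varepsilon$-lc Mori fibre space of dimension at most $d$ over $k_0$. Moreover, $\varepsilon$-lc weak Fano varieties of dimension $d$ over $k_0$ are birationally bounded.
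\end{corollary}

\begin{proof}
Put $m:=\lceil m_0\rceil$. The system $|-mK_X|$ is birational, its dimension is bounded by \eqref{eq:sections}, and its image has degree at most $m^{\dim X}V$. The generic fibre of an $\varepsilon$-lc Mori fibre space over a base $S$ satisfies the hypotheses of Theorem~\ref{thm:main} with $k=k_0(S)$ and $\Delta=0$. Finally, over $k_0$, subvarieties of bounded degree in a fixed projective space form a bounded family.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alexeev} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. \textbf{5} (1994).
\bibitem{AI} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020).
\bibitem{Berkovich} V.~G.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.
\bibitem{BM} F.~Bernasconi and G.~Martin, \emph{Bounding geometrically integral del Pezzo surfaces}, arXiv:2306.07000.
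\bibitem{BD} S.~Bhutani and S.~Das, \emph{Boundedness of geometrically integral $\varepsilon$-klt del Pezzo surfaces}, arXiv:2609.24968.
\bibitem{BTW} S.~Bhutani, H.~Tanaka and J.~Waldron, \emph{Boundedness of $\varepsilon$-klt del Pezzo surfaces over imperfect fields}, arXiv:2612.23399.
\bibitem{BG} R.~Bieri and J.~R.~J.~Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. \textbf{347} (1984).
\bibitem{BirkarI} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).
\bibitem{BirkarII} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).
\bibitem{Blickle} M.~Blickle, \emph{Test ideals via algebras of $p^{-e}$-linear maps}, J. Algebraic Geom. \textbf{22} (2013).
\bibitem{Canton} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.
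\bibitem{Das} O.~Das, \emph{On the boundedness of anti-canonical volumes of singular Fano $3$-folds in characteristic $p>5$}, arXiv:1808.02102.
\bibitem{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).
\bibitem{HK} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).
\bibitem{Jiang} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.
\bibitem{JM} M.~Jonsson and M.~Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).
\bibitem{Liu} J.~Liu, \emph{Boundedness of Fano threefolds in large characteristic}, I--III, preprints, 2026.
\bibitem{MS} M.~Musta\c t\u a and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014).
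\bibitem{Nakamaye} M.~Nakamaye, \emph{Seshadri constants at very general points}, Trans. Amer. Math. Soc. \textbf{357} (2005).
\bibitem{Poineau} J.~Poineau, \emph{Les espaces de Berkovich sont ang\'eliques}, Bull. Soc. Math. France \textbf{141} (2013).
\bibitem{Sato} K.~Sato, \emph{Boundedness of weak Fano threefolds with fixed Gorenstein index in positive characteristic}, arXiv:2403.02596.
\bibitem{Tanaka} H.~Tanaka, \emph{Unboundedness of regular del Pezzo surfaces over imperfect fields}, arXiv:2611.24087.
\bibitem{Xu} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).
\end{thebibliography}

\end{document}
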